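\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Milnor numbers and Fukaya categories]{Invariance of Milnor numbers and\\ Fukaya categories of Milnor fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Floer-theoretic version of the L\^e--Ramanujam $\mu$-constant theorem. Let $(f_t)$ be a family of holomorphic germs with an isolated singularity. For small $t$ the Milnor fibre of $f_t$ is a Stein subdomain of the Milnor fibre of $f_0$. We show that the restriction functor between their wrapped Fukaya categories is an equivalence if and only if the Milnor number is constant. Hence the wrapped Fukaya category and the symplectic cohomology of the Milnor fibre do not change along $\mu$-constant families, with no hypothesis on the Milnor radius. The proof applies a vanishing criterion for Lefschetz thimbles to the braid traced by the critical values of a generic linear form.
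\end{abstract}

\maketitle

\section{Introduction}

Let $f:(\Cc^n,0)\to(\Cc,0)$ be a holomorphic germ with an isolated singularity, $n\ge3$. By a theorem of L\^e and Ramanujam \cite{LR}, for $n\ne3$ the topological type of $f$ is constant in a family with constant Milnor number. The case $n=3$ was settled recently in \cite{OA}. Versions for polynomials are due to Bodin \cite{Bo} and to Bodin and Tib\u{a}r \cite{BT}. In \cite{LR} and \cite{Bo} the main step is to show that the part of a fibre lying between two spheres is a trivial cobordism. This cobordism is also a Stein cobordism, and we study its symplectic topology in the local case.

\subsection{Milnor fibres}
For $0<|\delta|\ll\epsilon\ll1$ the \emph{Milnor fibre} $F=f^{-1}(\delta)\cap B_\epsilon$ is a Stein domain of complex dimension $d=n-1$. Up to deformation it does not depend on $\epsilon$, $\delta$ or the coordinates, see \cite[\S2]{Ke}. We write $\W(F)$ for the category of twisted complexes over its wrapped Fukaya category \cite{GPS1,GPS2}. It is graded by the residue volume form, and has coefficients in $\Zz$ or in a field.

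\subsection{The vanishing cobordism}
Let $(f_t)$ be a family of germs depending holomorphically on $t\in(\Cc,0)$, with $f_t(0)=0$ and $f_0=f$. Let $\mu(t)$ be the Milnor number of $f_t$ at the origin. Choose a small $\epsilon$, a small $t\neq0$, a radius $\epsilon'\ll\epsilon$ which is a Milnor radius for $f_t$, and a small $\delta\ne0$, in this order. We get two Stein domains
$$F_t=f_t^{-1}(\delta)\cap B_{\epsilon'}\ \subset\ F_0=f_t^{-1}(\delta)\cap B_{\epsilon}.$$
The first is the Milnor fibre of $f_t$, and the second is a deformation of the Milnor fibre of $f_0$. The region between them is the \emph{vanishing cobordism}. The inclusion induces Viterbo's \emph{restriction functor} $\W(F_0)\to\W(F_t)$.

\subsection{Statement of the results}

\begin{theorem}\label{th:A}
For $t\neq0$ small enough the following conditions are equivalent:
\begin{enumerate}
\item $\mu(t)=\mu(0)$;
\item the cocores of the critical handles of the vanishing cobordism are zero objects of $\W(F_0)$;
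\item the restriction functor $\W(F_0)\to\W(F_t)$ is a quasi-equivalence.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:B}
Let $(f_t)_{t\in[0,1]}$ be a continuous family of germs with constant finite Milnor number. Then the Milnor fibres of $f_0$ and $f_1$ have quasi-equivalent categories $\W$. Over any field, their symplectic cohomologies are isomorphic graded algebras.
\end{theorem}

\begin{remark}
The closest earlier result is due to Fern\'andez de Bobadilla and Pe\l ka \cite{FP}; see also Auyeung \cite{Au}. They prove that the fixed point Floer cohomology of the iterates of the monodromy is constant in a $\mu$-constant family, and deduce that the multiplicity is constant. The monodromy is the identity on the vanishing cobordism, so these groups see only the ordinary homology of the cobordism. Both papers point out that its symplectic topology is not understood, because the Milnor radius of $f_t$ may tend to $0$ with $t$. Theorem \ref{th:A} says that the cobordism is invisible to wrapped Floer theory. This does not follow from its being a smooth product, see Example \ref{ex:3}.
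\end{remark}

\begin{remark}
We do not prove that the vanishing cobordism is trivial as a Weinstein cobordism, or that the links of $f_0$ and $f_t$ are contactomorphic. We obtain these stronger statements only in the special case of Example \ref{ex:1}.
\end{remark}

\begin{remark}
The $h$-cobordism theorem is not used, and $n=3$ is not an exception. We leave out $n=2$, where the vanishing cobordism of a $\mu$-constant family is a union of annuli.
\end{remark}

The main tool is the following criterion. Its terms are made precise in section \ref{sec:fib}.

\begin{theorem}\label{th:C}
Let $\pi:E\to D$ be a Lefschetz fibration. Let $\DD$ be a finite family of discs in $D$ whose boundaries are disjoint and avoid the critical values. Suppose that $\DD$ contains $D$ and a disc $\Delta_0$ concentric with $D$. Let
$$b=b_0\prod_{\Delta\in\DD}\tau_\Delta ,$$
where the $\tau_\Delta$ are Dehn twists along the circles $\partial\Delta$, all in the same direction, and $b_0$ is any braid supported inside $\Delta_0$. If $b$ acts trivially on thimbles, then the restriction functor $\W(E)\to\W(\pi^{-1}(\Delta_0))$ is a quasi-equivalence.
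\end{theorem}

We apply it to a generic linear form on $F_0$. When $t$ turns once around $0$, the critical values trace a braid of this form, as in L\^e's carousel \cite{Le}. The braid acts trivially on thimbles because, $\mu$ being constant, the smooth fibres $f_t^{-1}(\delta)$ extend over the whole $t$-disc. Finally $\pi^{-1}(\Delta_0)$ differs from $F_t$ only by subcritical handles.

Theorem \ref{th:C} is related to the principle that positive loops force Floer cohomology to vanish, developed by Chantraine, Colin and Dimitroglou Rizell \cite{CCD} and by Cant, Hedicke and Kilgore \cite{CHK}. Our braid does not directly give a positive loop of Legendrians, and we argue instead with Serre functors. That turning once around the base of a Lefschetz fibration gives the Serre functor is an idea of Kontsevich and Seidel, see \cite{Se3}.

\bigskip
Points of $\Cc^n$ are written $x=(z,y)\in\Cc\times\Cc^{n-1}$. We write $B_\rho$ for the closed ball of radius $\rho$ centred at $0$, and we put
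$$K(\eta,\rho)=\{|z|\le\eta,\ |y|\le\rho\},\qquad L_A(\rho)=\{|y|^2+A|z|^2\le\rho^2\}.$$
The sign of $d^c$ is such that $dd^c|x|^2$ is positive.

\section{Fibrations}\label{sec:fib}

\subsection{Pairs of domains}
We use the following results of Ganatra, Pardon and Shende \cite[Theorem 1.13 and \S11.1]{GPS2}. Let $\Omega'$ be a Weinstein subdomain of a Weinstein domain $\Omega$ of real dimension $2d$. Then $\W(\Omega)$ is generated by the cocores of the critical handles, those of index $d$. The restriction functor $\W(\Omega)\to\W(\Omega')$ is the quotient by the cocores of the critical handles which are not in $\Omega'$. The categories and the functor are invariant under deformation of the pair of Liouville domains.

We call the pair \emph{negligible} if the functor is a quasi-equivalence. This means that these cocores are zero objects, for one and hence for every handle decomposition. In particular conditions (2) and (3) of Theorem \ref{th:A} are equivalent.

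A \emph{shape} is a compact convex neighbourhood of $0$ in $\Cc^n$ which is invariant under $U(1)\times U(n-1)$ and has a unique supporting hyperplane at each boundary point with $z=0$ or $y=0$. The boxes $K(\eta,\rho)$, the ellipsoids $L_A(\rho)$ and their Minkowski combinations are shapes. Every supporting covector of a shape has the form
\begin{equation}\label{eq:cov}
a\,d|z|^2+a'\,d|y|^2,\qquad a,a'\ge0,\quad a|z|^2+a'|y|^2>0 .
\end{equation}
A shape $K$ is \emph{transverse} to a hypersurface $Y$ if $Y$ is smooth along $\partial K$ and no supporting covector at a point of $Y\cap\partial K$ vanishes on the tangent space of $Y$. This is an open condition. So we may replace a shape by a nearby smooth one of positive curvature, and we do so without comment.

Let $K'\subset\mathring K$ be two shapes transverse to a smooth hypersurface $Y$. Their Minkowski combinations foliate the region between them by strictly convex hypersurfaces. After a convex reparametrization we get a strictly plurisubharmonic function $\psi$ having $\partial K'$ and $\partial K$ as level sets. Thus $Y\cap K'\subset Y\cap K$ is a pair of Stein domains. It changes by a deformation when $K'$, $K$ and $Y$ move and remain transverse.

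\begin{lemma}\label{lem:pot}
Let $\varphi$ be a strictly plurisubharmonic function on $Y\cap K$ whose gradient points outwards along $Y\cap\partial K$ and $Y\cap\partial K'$. Then $d^c\varphi$ and $d^c\psi$ define deformation equivalent pairs of Liouville domains.
\end{lemma}

\begin{proof}
Let $\xi$ be the gradient of $\varphi$. Choose thin collars inside the two boundaries, bounded by level sets of $\psi$, on which both $\varphi$ and $\psi$ increase along $\xi$. Push the two boundaries to the lower ends of the collars. If $g$ is convex and non-decreasing, then $\varphi+g(\psi)$ is strictly plurisubharmonic and has no critical point in the collars.

Starting from $g=0$, make $g$ grow on the outer collar only, until some level set of the function separates the two ends of that collar. Take this level set as the outer boundary; it is isotopic to the former one along the gradient flow. Do the same for the inner collar, leaving $g$ unchanged below it. Finally interpolate linearly to $\psi$. Throughout, the function increases along $\xi$ on the collars and keeps the separating level sets already obtained.
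\end{proof}

\subsection{Lefschetz fibrations}
Let $Y$ be a smooth hypersurface, $E=Y\cap K(\eta,\epsilon)$, $D=\{|z|\le\eta\}$ and $\pi=z:E\to D$. We say that $E$ is \emph{fibred} if $\pi$ has finitely many critical points, all in the interior, and its fibres are transverse to $\{|y|=\epsilon\}$. It is a \emph{Lefschetz fibration} if moreover the critical points are non-degenerate and have distinct values.

We recall how a fibred $E$ becomes an exact symplectic fibration; compare \cite[\S15]{Se1} and \cite[\S6]{GP}. The form $\theta=d^c|y|^2$ makes the regular fibres Stein domains. By Gray's theorem the ends of the completed fibres can be identified with one another, smoothly in $z$. Enlarge the fibres by a collar in these ends, and extend $\theta$ so that $\pi$ and $\theta$ are products near the new horizontal boundary. Put
$$\lambda=\theta+C\,d^c e^{\kappa|z|^2}.$$
Let $C\to\infty$. Away from the critical points, the Liouville field of $\lambda$ tends to the sum of the fibrewise Liouville field and the horizontal lift of an outward radial field on $D$ of size $O(\kappa^{-1/2})$. So if $\kappa$, and then $C$, are large, it points outwards along the vertical boundary and along all the intermediate horizontal boundaries. By Lemma \ref{lem:pot} the total space is the Stein domain $E$, up to deformation. The same holds for the pair
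$$Y\cap K(\eta',\epsilon/2)\subset E,$$
provided that no critical value has modulus $\eta'$ and that the fibres are transverse to all the spheres $|y|=\rho$ with $\epsilon/2\le\rho\le\epsilon$. This subdomain differs from $\pi^{-1}(\{|z|\le\eta'\})$ only by a collar.

Suppose now that $E$ is a Lefschetz fibration and that the coefficients are a field. We take the fibre over $-\eta$ as a stop. Let $\F$ be the triangulated category of twisted complexes over the partially wrapped Fukaya category. Let $Q:\F\to H^0\W(E)$ be the exact functor which forgets the stop.

A \emph{vanishing path} $\alpha$ is an embedded arc joining a point of $\partial D\setminus\{-\eta\}$ to a critical value and avoiding the other critical values. Its \emph{thimble} is an exact Lagrangian disc, made cylindrical in the usual way. It defines an object $T_\alpha$ of $\F$ up to shift, and we write $\approx$ for isomorphism up to shift. We order $\partial D\setminus\{-\eta\}$ in the direction of wrapping. A \emph{distinguished basis} is a system of disjoint vanishing paths, one for each critical value, numbered in the order of their ends on $\partial D$. We use three known facts.

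\begin{itemize}
\item[(F1)] The thimbles $T_1,\dots,T_m$ of a distinguished basis form a full exceptional collection of $\F$, with $\Hom^*(T_i,T_j)=0$ for $i>j$. Morphisms out of $T_\alpha$ are computed by sliding the end of $\alpha$ towards the stop. So $\Hom^*(T_\alpha,T_\beta)=HF^*(T_\alpha,T_\beta)$ when $\alpha$ ends after $\beta$. See \cite[Corollary 1.17]{GPS2} and its proof.
\item[(F2)] An isotopy of exact cylindrical Lagrangians which avoids the stop gives an isomorphism in $\F$. A positive isotopy from $L$ to $L^+$, which may cross the stop, gives a continuation morphism $L^+\to L$, and $Q$ sends it to an isomorphism. See \cite[\S3]{GPS1} and \cite[\S2]{GPS2}.
\item[(F3)] Let $\Delta_0$ be a smaller disc concentric with $D$, with no critical value on its boundary. Choose disjoint vanishing paths which avoid $\Delta_0$, one for each critical value outside $\Delta_0$. Up to deformation, $E$ is obtained from $\pi^{-1}(\Delta_0)$ by attaching critical handles whose cocores are their thimbles. See \cite[\S6]{GP} and \cite[\S16]{Se1}.
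\end{itemize}

By (F1) and \cite{BK}, the category $\F$ has a Serre functor $S$, so that $\Hom(X,SX')\cong\Hom(X',X)^\vee$. Let $\tau_D$ be the Dehn twist along $\partial D$ which drags the end of a path once around in the direction of wrapping.

\begin{lemma}\label{lem:serre}
For every vanishing path $\alpha$ we have $T_{\tau_D\alpha}\approx ST_\alpha$. There is a morphism $c_\alpha:ST_\alpha[-d]\to T_\alpha$ such that $Q(c_\alpha)$ is an isomorphism.
\end{lemma}

\begin{proof}
Choose a distinguished basis $(\alpha_1,\dots,\alpha_{m-1},\alpha)$, and slide the end of $\alpha$ until it lies just before $-\eta$. Let $\alpha^+$ be a small perturbation of $\alpha$ which ends just after $-\eta$ and meets $\alpha$ only at the critical value. It is isotopic to $\tau_D\alpha$, and $(\alpha^+,\alpha_1,\dots,\alpha_{m-1})$ is a distinguished basis. Write $T=T_\alpha$ and $T^+=T_{\alpha^+}$. Both $T^+$ and $ST$ are exceptional objects in the right orthogonal of $T_{\alpha_1},\dots,T_{\alpha_{m-1}}$. This orthogonal is generated by $T^+$, so $T^+\approx ST$.

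The disc $T^+$ is a positive push-off of $T$. Grade it so that the continuation morphism $c_\alpha:T^+\to T$ has degree $0$. Then $HF^*(T^+,T)=H^*(T)$ is one-dimensional, in degree $0$. By duality $HF^*(T,T^+)$ lies in degree $d$, and by (F1) it equals $\Hom^*(T,T^+)$. As $\Hom^*(T,ST)$ lies in degree $0$, we get $T^+\cong ST[-d]$. The last assertion is (F2).
\end{proof}

A \emph{braid} is a mapping class of $D$ which fixes $\partial D$ pointwise and preserves the set of critical values. It \emph{acts trivially on thimbles} if $T_{b\alpha}\approx T_\alpha$ in $\F$, for every vanishing path $\alpha$ and every field of coefficients.

\begin{lemma}\label{lem:triv}
Let $(E_t)_{|t|\le r}$ be a smooth family of fibred domains which are Lefschetz fibrations for $|t|=r$. Fix $t_1$ with $|t_1|=r$. Then the braid $b$ traced by the critical values of $E_t$ along the circle $|t|=r$ acts trivially on the thimbles of $E_{t_1}$.
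\end{lemma}

\begin{proof}
Carry out the construction of $\lambda$ for all $t$ at once. It modifies the fibres only near their boundary, so degenerate critical points for $|t|<r$ do no harm. We get a family of Liouville domains with stops over the whole disc $|t|\le r$.

By Moser's argument the completed fibres over $-\eta$ are identified with the one at $t_1$, and their Liouville forms differ by differentials of compactly supported functions. Take the collars long enough to contain these supports, and absorb the differentials by adding an exact form to $\theta$. The stops are then copies of one Liouville domain. The parameter space is contractible, so we can apply Moser's argument and the contact isotopy extension theorem. They identify the completion of each $E_t$ with that of $E_{t_1}$, by an exact symplectomorphism which is cylindrical at infinity, preserves the stop and depends smoothly on $t$.

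Let $h_s$, $0\le s\le2\pi$, be an isotopy of $D$, fixed on $\partial D$, which carries the critical values for $t_1$ to those for $t_1e^{is}$. Thus $b$ is the class of $h_{2\pi}$. Under our identifications, the thimbles of $h_s(\alpha)$ in $E_{t_1e^{is}}$ form an isotopy from $T_\alpha$ to $T_{b\alpha}$ which avoids the stop. Now apply (F2).
\end{proof}

\section{Braids and thimbles}

In this section we prove Theorem \ref{th:C}. Replacing $b$ by $b^{-1}$ if necessary, we may suppose that all the twists have the direction of $\tau_D$. We represent $\tau_\Delta$ by a map supported in a thin collar inside $\partial\Delta$, and $b_0$ by a map supported away from the collar of $\Delta_0$. We may absorb in $b_0$ the twists along discs contained in the interior of $\Delta_0$. All the factors of $b$ then have disjoint supports.

For each critical value $p\notin\Delta_0$ choose a vanishing path $\gamma_p$. We ask that it cross once the boundary of each disc of $\DD$ containing $p$, and that it avoid the other discs. Working from the larger discs to the smaller ones, we can choose these paths disjoint. By (F3) it is enough to prove that each $T_{\gamma_p}$ is zero in $\W(E)$.

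Fix $p$, write $\gamma=\gamma_p$, and work over a field. Let
$$D=\Delta_1\supset\Delta_2\supset\dots\supset\Delta_e$$
be the discs of $\DD$ containing $p$, and let $\Delta_{e+1}$ be a very small disc centred at $p$. Put $\tau_i=\tau_{\Delta_i}$. Let $\Gamma_i$ be the set of vanishing paths which follow $\gamma$ from $\partial D$ until it enters $\Delta_i$, and then stay in $\Delta_i$. We have $\Gamma_{i+1}\subset\Gamma_i$ and $\tau_i\Gamma_i=\Gamma_i$. Let $\A_i\subset\F$ be the triangulated subcategory generated by the $T_\alpha$ with $\alpha\in\Gamma_i$.

\begin{lemma}\label{lem:sub}
The category $\A_i$ has a Serre functor $S_i$, and $S_iT_\alpha\approx T_{\tau_i\alpha}$ for $\alpha\in\Gamma_i$. There is a morphism $\iota_{i,\alpha}:S_iT_\alpha\to ST_\alpha$ through which every morphism from an object of $\A_i$ to $ST_\alpha$ factors.
\end{lemma}

\begin{proof}
Choose disjoint paths to the critical values outside $\Delta_i$, avoiding $\Delta_i\cup\gamma$ and ending before $\gamma$. Every distinguished basis of $\Delta_i$, prolonged parallel to $\gamma$, completes them to a distinguished basis of $D$. By (F1) its thimbles form a full exceptional collection in the left orthogonal of the thimbles of the chosen paths. Every $\alpha\in\Gamma_i$ is the last path of such a basis. Hence this orthogonal is $\A_i$, and $\A_i$ has a Serre functor.

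If $(\alpha_1,\dots,\alpha_{j-1},\alpha)$ is a distinguished basis of $\Delta_i$, so is $(\tau_i\alpha,\alpha_1,\dots,\alpha_{j-1})$. As in Lemma \ref{lem:serre}, this gives $S_iT_\alpha\approx T_{\tau_i\alpha}$. Finally
$$\Hom(X,S_iT_\alpha)\cong\Hom(T_\alpha,X)^\vee\cong\Hom(X,ST_\alpha),$$
naturally in $X\in\A_i$. By Yoneda's lemma this isomorphism is composition with a morphism $\iota_{i,\alpha}$.
\end{proof}

For $\alpha\in\Gamma_i$ we put
$$c_{i,\alpha}=c_\alpha\circ\iota_{i,\alpha}[-d]:\ S_iT_\alpha[-d]\longrightarrow T_\alpha .$$
The next lemma is the main step.

\begin{lemma}\label{lem:key}
For $1\le i\le e+1$ and $\alpha\in\Gamma_i$, the morphism $Q(c_{i,\alpha})$ has a right inverse.
\end{lemma}

\begin{proof}
For $i=1$ we have $\A_1=\F$, and this is Lemma \ref{lem:serre}. Suppose that the assertion holds for $1,\dots,i$, with $i\le e$, and let $\alpha\in\Gamma_{i+1}$. Put $\beta_{i+1}=\alpha$, and $\beta_j=\tau_j\beta_{j+1}$ for $j=i,\dots,1$. Then $\beta_{j+1}\in\Gamma_j$. By Lemma \ref{lem:sub}, for suitable gradings the morphisms $c_{j,\beta_{j+1}}$ form a chain
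$$T_{\beta_1}\longrightarrow T_{\beta_2}\longrightarrow\cdots\longrightarrow T_{\beta_i}\xrightarrow{\ c_{i,\alpha}\ }T_\alpha .$$
Call the composite $u$. By induction $Q(u)$ has a right inverse. Since the last arrow factors through $c_\alpha$, we have $u=c_\alpha\circ v$ for some $v:T_{\beta_1}\to ST_\alpha[-d]$.

We claim that $T_{\beta_1}$ belongs to $\A_{i+1}$. Write $b=\tau_1\cdots\tau_i\,b'$. Each factor of $b'$ is supported either in $\Delta_{i+1}$, or in a disc which does not contain $p$ and is disjoint from $\Delta_{i+1}\cup\gamma$. So $b'$ preserves $\Gamma_{i+1}$. As $b$ acts trivially on thimbles and $\beta_1=\tau_1\cdots\tau_i\alpha$, we get
$$T_{\beta_1}\approx T_{b^{-1}\beta_1}=T_{(b')^{-1}\alpha}\in\A_{i+1}.$$

By Lemma \ref{lem:sub}, $v$ therefore factors through $\iota_{i+1,\alpha}[-d]$. Hence $u$ factors through $c_{i+1,\alpha}$, and $Q(c_{i+1,\alpha})$ has a right inverse.
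\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
The disc $\Delta_{e+1}$ contains only one critical value. So $\A_{e+1}$ is generated by the exceptional object $T_\gamma$, and $S_{e+1}T_\gamma\cong T_\gamma$. Therefore
$$c_{e+1,\gamma}\in\Hom(T_\gamma[-d],T_\gamma)=\Hom^d(T_\gamma,T_\gamma)=0 .$$
By Lemma \ref{lem:key} the zero morphism into $Q(T_\gamma)$ has a right inverse. Thus $Q(T_\gamma)=0$.

This proves the theorem over every field. The integral wrapped complex of $T_\gamma$ with itself is a homotopy colimit of free complexes, and its tensor product with a field computes the wrapped cohomology over that field. Vanishing over $\mathbb Q$ shows that its cohomology is torsion. Vanishing over $\mathbb F_\ell$ shows that multiplication by the prime $\ell$ is injective on it. So this cohomology is zero, and $T_\gamma$ is also zero over $\Zz$.
\end{proof}

\section{Family of germs}\label{sec:fam}

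From now on $(f_t)$ is a holomorphic family with $\mu(t)=\mu(0)$. By conservation of the Milnor number, there is a ball $U$ in which $f_t$ has no critical point other than the origin, for all small $t$. We put
$$Y_{t,\delta}=f_t^{-1}(\delta)\cap U,\qquad X_t=Y_{t,0}.$$
Thus $X_t\setminus\{0\}$ is smooth, and $Y_{t,\delta}$ is smooth for $\delta\ne0$ and for \emph{all} small $t$. This is the only use we make of the hypothesis on $\mu$.

Fix a sequence $(t_\nu,\delta_\nu)\to(0,0)$ with $t_\nu\delta_\nu\neq0$.

\begin{lemma}\label{lem:gen}
Almost every linear form $z$ has the following properties.
\begin{itemize}
\item The restriction of $f_0$ to $\{z=0\}$ has an isolated singularity.
\item On each $Y_{t_\nu,\delta_\nu}$, the critical points of $z$ are non-degenerate and have distinct values.
\item On each $X_{t_\nu}\setminus\{0\}$, they are non-degenerate and have distinct non-zero values.
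\end{itemize}
\end{lemma}

\begin{proof}
The first property is classical \cite{Te}. Let $Z$ be one of the countably many manifolds in the statement. The pairs $(x,\ell)$, where $x\in Z$ and $\ell$ is a linear form vanishing on $T_xZ$, form a manifold of dimension $n$. The critical points of $\ell|_Z$ are non-degenerate exactly when $\ell$ is a regular value of the second projection, and Sard's theorem applies. Near a regular point, the critical point is a holomorphic function $x(\ell)$, and the critical value $\ell(x(\ell))$ has differential $x(\ell)\neq0$. Hence a critical value vanishes, or two of them coincide, only on a countable union of hypersurfaces.
\end{proof}

After scaling $z$ and making a unitary change of coordinates, we may suppose that $z$ is the first coordinate. Choose $\epsilon$ so small that, in $B_{2\epsilon}$, the form $z$ has no critical point on $X_0\setminus\{0\}$, and $X_0\cap\{z=0\}$ is transverse to all spheres centred at $0$. Then choose $\eta\ll\epsilon$ and $r_0\ll\eta$ so that, for $|t|,|\delta|\le r_0$:
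\begin{itemize}
\item the fibres of $z$ on $Y_{t,\delta}$ over $D=\{|z|\le\eta\}$ are smooth near, and transverse to, the spheres $|y|=\rho$ with $\epsilon/2\le\rho\le\epsilon$;
\item the critical values of $z$ on $E_{t,\delta}=Y_{t,\delta}\cap K(\eta,\epsilon)$ have modulus less than $\eta/2$.
\end{itemize}
For $\delta\ne0$ all the domains $E_{t,\delta}$ are fibred.

Let $\Pi$ be the polar surface, defined by $\partial f_t/\partial y=0$, with $x\in K(\eta,\epsilon)$ and $|t|,|f_t(x)|<r_0$. It is a complete intersection, and the map $(t,f_t):\Pi\to\Cc^2$ is finite over the bidisc. Only the origin lies above $(0,0)$. Put
$$R(Z,t,\delta)=\prod\big(Z-z(x)\big),$$
where the product runs over the points of $\Pi$ above $(t,\delta)$, counted with multiplicity. This is a monic polynomial in $Z$ with holomorphic coefficients. For $\delta\ne0$ its roots are the critical values of $E_{t,\delta}$. They are all simple exactly when $E_{t,\delta}$ is a Lefschetz fibration.

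Theorem \ref{th:A} is unchanged if we replace $t$ by a power of $t$, and the $t_\nu$ by roots. By Puiseux's theorem we may therefore suppose that
$$R(Z,t,0)=Z^{m_0}\prod_{j=1}^k\big(Z-z_j(t)\big),$$
where the $z_j$ are holomorphic, vanish at $t=0$ and are not identically zero.

\begin{lemma}\label{lem:circle}
The functions $z_j$ are distinct. Let $r>0$ be small. For $|t|=r$, the form $z$ is a submersion on $X_t$ at every point with $z=0$ and $0<|y|\le\epsilon$. If $\delta\neq0$ is small compared with $r$, then $E_{t,\delta}$ is a Lefschetz fibration for all $|t|=r$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gen} the non-zero roots of $R(Z,t_\nu,0)$ are simple, so the $z_j$ are distinct. Each branch of the curve $\Pi\cap\{f_t=0\}$ at the origin meets $\{t=t_\nu\}$ for large $\nu$. By Lemma \ref{lem:gen} again, no branch other than the $t$-axis lies in $\{z=0\}$. This gives the second assertion.

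The discriminant of $R$ does not vanish at $(t_\nu,\delta_\nu)$. So it can be written $\delta^aG(t,\delta)$, with $G(t,0)$ not identically zero. For small $r$ the function $G(t,0)$ has no zero on $|t|=r$. Then neither has $G(t,\delta)$, for small $\delta$.
\end{proof}

As $\delta\to0$, $k$ of the critical values tend to the $z_j(t)$ and the others tend to $0$, uniformly on $|t|=r$. We call them \emph{outer} and \emph{inner} respectively.

\begin{lemma}\label{lem:braid}
Let $r$, and then $\delta\ne0$, be small. The braid traced by the critical values of $E_{t,\delta}$ along $|t|=r$ has the form required in Theorem \ref{th:C}. The disc $\Delta_0$ does not depend on $\delta$, and the critical values in it are exactly the inner ones.
\end{lemma}

\begin{proof}
Put $z_0=0$, and let $N\ge2$ exceed all the orders $\ord(z_i-z_j)$, $i\neq j$. For $1\le l\le N$, a \emph{class of level $l$} is an equivalence class of $\{0,\dots,k\}$ for the relation $\ord(z_i-z_j)\ge l$. There is one class of level $1$, and the classes of level $N$ are singletons. If $J$ is a class of level $l$, the series $z_j$ with $j\in J$ have the same part $p_J(t)$ of degree less than $l$. Let $\Delta_J(t)$ be the disc with centre $p_J(t)$ and radius $r^{l-1/2}$.

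The classes $J'\subset J$ of level $l+1$ satisfy $p_{J'}=p_J+a_{J'}t^l$, with distinct constants $a_{J'}$. So for small $r$ the discs $\Delta_{J'}(t)$ are disjoint and lie well inside $\Delta_J(t)$. Let $t=t_1e^{is}$, where $|t_1|=r$. The rigid motion
$$m_J:\ w\longmapsto p_J(t)+e^{ils}\big(w-p_J(t_1)\big)$$
carries $\Delta_J(t_1)$ onto $\Delta_J(t)$, and each $\Delta_{J'}(t_1)$ onto $\Delta_{J'}(t)$. On $\Delta_{J'}(t_1)$ the motions $m_{J'}$ and $m_J$ differ by the rotation of angle $s$ about the centre.

Define an isotopy of $D$ as follows. It is the identity outside the disc of level $1$. On the part of $\Delta_J(t_1)$ outside the smaller discs it is $m_J$, except in a thin collar of $\partial\Delta_J(t_1)$, where we interpolate the rotation of angle $s$. At $s=2\pi$ every $m_J$ is the identity. What remains is one Dehn twist in each collar, and these twists all have the same direction.

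Let $\delta$ be small. The disc of level $N$ with $J=\{j\}$, $j\ge1$, contains exactly one critical value, which is outer. The disc $\Delta_0$ of level $N$ with $J=\{0\}$ is centred at $0$ and contains the inner ones. Correct the isotopy inside the discs of level $N$ so that it follows the critical values. A disc with one marked point has trivial mapping class group, so this only adds a braid $b_0$ supported inside $\Delta_0$. Finally the disc of level $1$ contains all the critical values, and we may replace it by $D$.
\end{proof}

By Lemmas \ref{lem:triv}, \ref{lem:circle} and \ref{lem:braid}, Theorem \ref{th:C} applies to $E_{t,\delta}$ for every small $t\ne0$, provided that $\delta\ne0$ is small compared with $t$.

\section{Around the singularity}

It remains to compare $E_{t,\delta}$ with $F_0$, and $\pi^{-1}(\Delta_0)$ with $F_t$. The first lemma is a variant of an argument of Milnor \cite[\S3]{Mi}.

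\begin{lemma}\label{lem:milnor}
Let $X$ be a hypersurface with an isolated singularity at $0$. There is a ball in which no covector of the form \eqref{eq:cov} vanishes on a tangent space of $X\setminus\{0\}$. In particular every shape contained in this ball is transverse to $X$.
\end{lemma}

\begin{proof}
Otherwise the curve selection lemma gives a real analytic arc $(x(s),a(s),a'(s))$ of such covectors, with $a+a'=1$, $x(0)=0$ and $x(s)\in X\setminus\{0\}$ for $s>0$. Along it
$$a\,\frac{d|z|^2}{ds}+a'\,\frac{d|y|^2}{ds}=0 .$$
Each of $|z|^2$ and $|y|^2$ either vanishes identically or has positive derivative for small $s>0$. This contradicts $a|z|^2+a'|y|^2>0$.
\end{proof}

We suppose that the $\epsilon$ of section \ref{sec:fam} was chosen so that Lemma \ref{lem:milnor} holds for $X_0$ in $B_{2\epsilon}$. We also take $r_0$ so small that the Minkowski combinations of $B_\epsilon$ and $K(\eta,\epsilon)$ are transverse to $Y_{t,\delta}$ for $|t|,|\delta|\le r_0$. Fix a small $t\neq0$. Choose $\epsilon'<\min(\eta,\epsilon/4)$ so that Lemma \ref{lem:milnor} holds for $X_t$ in $B_{2\epsilon'}$. Put
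$$\varphi_A=|y|^2+A|z|^2,\qquad \eta_A=\frac{\epsilon}{2\sqrt A}.$$

\begin{lemma}\label{lem:thin}
If $A$ is large enough, then:
\begin{enumerate}
\item every shape $K$ with $L_A(\epsilon/2)\subset K\subset K(\eta_A,\epsilon/2)$ is transverse to $X_t$;
\item at every critical point of $\varphi_A$ on $(X_t\setminus\{0\})\cap L_A(\epsilon/2)$, the Hessian is positive definite on a real subspace of dimension $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails for a sequence $A\to\infty$. The points of non-transversality subconverge to a point $(0,y)$ of $X_t$, and $\epsilon'\le|y|\le\epsilon/2$ by Lemma \ref{lem:milnor}. If $|y|=\epsilon/2$, then $(z,|y|^2)$ is a submersion on $X_t$ near this point. So no covector \eqref{eq:cov} vanishes on $X_t$ there, a contradiction.

Let then $|y|<\epsilon/2$, and use the coordinate $w=\sqrt A\,z$. The shape now contains the ball of radius $\epsilon/2$ and lies in $\{|w|\le\epsilon/2\}$. Its unit normal $(\nu_w,\nu_y)$ at a boundary point $(w,y')$ therefore satisfies $|\nu_w|\,\epsilon/2+|y'|\ge\epsilon/2$. So $|\nu_w|$ is bounded away from $0$ along the sequence. In the coordinates $(z,y)$, the direction of the supporting covector subconverges to $\operatorname{Re}(\zeta\,dz)$ with $\zeta\ne0$. By Lemma \ref{lem:circle} this covector does not vanish on $X_t$ at $(0,y)$, again a contradiction.

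We prove (2). By Lemma \ref{lem:milnor} the critical points satisfy $|y|\ge\epsilon'$. So they approach the compact set $X_t\cap\{z=0,\ \epsilon'\le|y|\le\epsilon/2\}$ as $A\to\infty$. By Lemma \ref{lem:circle} we can cover this set by finitely many relatively compact charts of $X_t$ with coordinates $(z,u)$, $u\in\Cc^{n-2}$. In them the Hessian of $\varphi_A$ is $2A|dz|^2+H$. Here $H$ is the Hessian of $|y|^2$, which is bounded and independent of $A$.

The function $|y|^2$ is strictly plurisubharmonic in $u$. So there is $c>0$ such that $H(v)+H(iv)\ge2c|v|^2$ on $\ker dz$. Let $V\subset\ker dz$ be spanned by the eigenvectors of $H|_{\ker dz}$ with eigenvalue less than $c$. Then $V\cap iV=0$. Hence $H\ge c$ on a real subspace of $\ker dz$ of dimension $n-2$. Add the $z$-direction to this subspace. For large $A$, the form $2A|dz|^2+H$ is positive definite on the sum, which has dimension $n$.
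\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
We have seen that (2) and (3) are equivalent.

Suppose that $\mu(t)=\mu(0)$. Keep $t$ and $\epsilon'$ as above. Fix $A$ as in Lemma \ref{lem:thin}, so large that $\eta_A$ is less than the radius of $\Delta_0$. Then take $\delta\ne0$ small, and write $Y=Y_{t,\delta}$ and $E=E_{t,\delta}$. For small $\delta$ the inner critical values lie in $\{|z|<\eta_A\}$. Moreover each compact family of shapes used below is transverse to $Y$, since it is transverse to $X_t$.

By Theorem \ref{th:C} the pair $\pi^{-1}(\Delta_0)\subset E$ is negligible. Shrinking $\Delta_0$ to the radius $\eta_A$ crosses no critical value. So the pair $Y\cap K(\eta_A,\epsilon/2)\subset E$ is negligible. By Lemma \ref{lem:thin}(1) we can deform this box to an ellipsoid, and
$$Y\cap L_A(\epsilon/2)\subset E$$
is negligible.

The conclusion of Lemma \ref{lem:thin}(2) persists under small perturbations. So, after a Morse perturbation, the critical points of $\varphi_A$ on $Y$ between $L_A(\epsilon')$ and $L_A(\epsilon/2)$ have index at most $2d-n=d-1$. These handles are subcritical. Hence the pair $Y\cap L_A(\epsilon')\subset E$ has a handle decomposition with the same critical handles as the previous pair, and it is negligible too.

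Finally deform $K(\eta,\epsilon)$ to $B_\epsilon$ by Minkowski combinations. Then deform $L_A(\epsilon')$ to $L_1(\epsilon')=B_{\epsilon'}$ by decreasing $A$. By Lemma \ref{lem:milnor} all these shapes are transverse to $Y$. We conclude that $F_t\subset F_0$ is negligible, which is (3).

Conversely suppose that (2) holds, and let $T$ be one of the cocores. The vanishing cycles of a Morsification of $f_0$ are Lagrangian spheres in the completion of $F_0$, and they form a basis of $H_d(F_0;\Zz)$, see \cite[\S2]{Ke}. The Floer cohomology of $T$ with each of them is zero, hence so is their intersection number. By duality the class of $T$ in $H^d(F_0;\Zz)$ is zero. The classes of the cocores generate the kernel of $H^d(F_0;\Zz)\to H^d(F_t;\Zz)$. So this map is injective, and $\mu(0)\le\mu(t)$. The opposite inequality is the semicontinuity of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
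Let $\mu$ be the common Milnor number. By finite determinacy we may replace each $f_t$ by its jet of order $\mu+1$. The jets with Milnor number $\mu$ form a locally closed algebraic set, and $f_0$ and $f_1$ lie in the same connected component of it. So they are joined by a chain of irreducible algebraic curves in this set. By Theorem \ref{th:A}, the quasi-equivalence class of $\W$ is locally constant on the normalization of each curve. This proves the first assertion.

Over a field, the symplectic cohomology of a Weinstein domain is isomorphic, as a graded algebra, to the Hochschild cohomology of its wrapped Fukaya category \cite{Ga,CDGG}. This proves the second assertion.
\end{proof}

\section{Examples}

\begin{example}\label{ex:1}
The multiplicity of the origin in the fibre of $\Pi$ above $(t,0)$ is $\mu(f_t)+\mu(f_t|_{z=0})$, see \cite{Te}. So the number $k$ of outer critical values is the drop of the Milnor number of the hyperplane section.

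Suppose that this Milnor number is finite and constant for some linear form $z$, generic or not. This is the case for a $\mu$-constant family $f_t=g_t(y)+z^N$. Then $k=0$ and Theorem \ref{th:C} is not needed: the proof of Theorem \ref{th:A} shows that the vanishing cobordism is subcritical up to deformation. For $n\ge4$ it is a smooth product \cite{LR}, hence a trivial Weinstein cobordism by the $h$-principle of Cieliebak and Eliashberg \cite[Corollary 14.2]{CE}. In this case the links are contactomorphic.
\end{example}

\begin{example}\label{ex:2}
Let $f_t=x_1^5+tx_1x_2^6+x_2^7x_3+x_3^{15}$ be the family of Brian\c{c}on and Speder \cite{BS}. Here $\mu(t)=364$ for small $t$, while the Milnor number of a generic plane section drops from $28$ to $26$. So $k=2$, and outer critical values do occur in $\mu$-constant families. In this weighted homogeneous example one could also compare the Milnor fibres directly, by means of a weighted norm.
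\end{example}

\begin{example}\label{ex:3}
Let $M$ be the product of Ramanujam's contractible surface with itself. It is a smooth affine variety diffeomorphic to $\Rr^8$, with non-zero symplectic cohomology \cite{SS,Se2}. So $\W(M)\ne0$. The deformation of $M$ to its tangent space at a point is a smooth algebraic family of affine varieties, with general fibre $M$ and special fibre $\Cc^4$. All the fibres are diffeomorphic, but $\W(\Cc^4)=0$. Thus constant topology in a holomorphic family does not by itself make the wrapped Fukaya category constant. Here the extra critical values of a linear form escape to infinity as $t\to0$, and Lemma \ref{lem:triv} does not apply.
\end{example}

\end{document}
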